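\documentclass[a4paper,oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calR}{\mathcal R}
\newcommand{\calH}{\mathcal H}
\newcommand{\calB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}
\title[Multipliers of bounded $s$-variation in arbitrary UMD spaces]{A universal exponent for Fourier multipliers of bounded $s$-variation in UMD spaces}
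\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a scalar function of bounded $s$-variation with $s<4/3$ is a Fourier multiplier on $L^p(\R;X)$ for every UMD space $X$ and every $p\in(1,\infty)$. More generally, consider operator-valued symbols on $\R^d$ whose $s$-variation is measured in an $\calR$-bounded space of operators of Fourier type $a$. These are multipliers between arbitrary UMD spaces if $s'>(d+1)a'$, and this threshold is optimal for all $d$ and $a$. For scalar symbols on the line the conclusion fails when $s>3/2$, even in intermediate UMD spaces. The tools are a version of Chang's lemma for UMD spaces, an entropy estimate for multi-frequency Hilbert transforms, and a construction of UMD twisted sums.
\end{abstract}
\maketitle

\section{Introduction}
A basic question about a Fourier multiplier operator $T_mf=\mathcal F^{-1}(m\widehat f)$ is how rough the symbol $m$ may be before $L^p$-boundedness is lost. For symbols with jumps, roughness is naturally measured by the spaces $V^s$ of functions of bounded $s$-variation. Stechkin's theorem covers $s=1$. For scalar-valued functions, Rubio de Francia's inequality \cite{RdF} allows one to go much further.

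\begin{theorem}[Coifman, Rubio de Francia and Semmes \cite{CRS}]\label{thm:CRS}
Let $p\in(1,\infty)$ and $s\in[1,\infty)$ satisfy $\frac1s>|\frac1p-\frac12|$. If $m\colon\R\to\C$ is bounded and has uniformly bounded $s$-variation on the dyadic intervals, then $T_m$ is bounded on $L^p(\R)$.
\end{theorem}

In particular, for $s\le2$ every $m\in V^s(\R)$ is a multiplier for all $p\in(1,\infty)$. So there is a range of $s$ in which the space on which $T_m$ acts plays no role. We ask whether such a range exists for vector-valued functions.

\subsection{The vector-valued setting}
Stechkin's theorem holds on $L^p(\R;X)$ exactly when $X$ is a UMD space. In the earlier results for $s>1$ that we know of, the admissible exponents depend on finer properties of $X$.

Berkson and Gillespie \cite{BG} treated a class of interpolation spaces. Berkson \cite{Be} used the James inequalities for super-reflexive spaces to obtain a $V^s$-functional calculus for some $s>1$ depending on the space and the operator. Hyt\"onen and Potapov \cite{HP} extended Theorem \ref{thm:CRS} to operator-valued symbols, assuming a vector-valued form of Rubio de Francia's inequality. They measure the variation in the Minkowski functional of an $\calR$-bounded set. Banach function spaces were studied in \cite{ALV}.

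Our starting point is the work of Deng, Lorist and Veraar \cite{DLV}. They assume that $X$ is \emph{intermediate UMD}, that is, $X=[X_0,H]_\theta$ for a UMD space $X_0$, a Hilbert space $H$ and $\theta\in(0,1]$. They prove weighted bounds for $m\in V^s(\R;\calL(X,Y))$ when $s<2/(2-\theta)$, and ask for analogues on $\R^d$ \cite[Theorem 5.1 and Problem 3]{DLV}. This range shrinks to $s=1$ as $\theta\to0$. Their proof uses a variational Carleson inequality. Carleson's theorem has since been proved in every UMD space by Di Plinio \cite{DP}, and its variational Walsh analogue in \cite{CJOW}. The packing exponents in these papers come from a uniformly convex renorming, so they too depend on $X$.

\subsection{Main results}
We show that there is a range of $s$ which is valid for all UMD spaces at once, and that it is strictly smaller than the scalar range. The spaces $V^s(\R^d;E)$ are defined in Section \ref{ss:V}.

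\begin{theorem}\label{thm:scalar}
Let $d\ge1$ and $s\in[1,\infty)$.
\begin{enumerate}
\item[(i)] If $s<1+\frac1{2d+1}$, then $T_m$ is bounded on $L^p(\R^d;X)$ for every $m\in V^s(\R^d;\C)$, every UMD space $X$ and every $p\in(1,\infty)$.
\item[(ii)] If $s>1+\frac1{2d}$, there are an intermediate UMD space $X$ and an $m\in V^s(\R^d;\C)$ such that $T_m$ is unbounded on $L^p(\R^d;X)$ for every $p\in(1,\infty)$.
\end{enumerate}
\end{theorem}

On the line the two exponents are $4/3$ and $3/2$. One consequence is a form of Stone's theorem: the spectral family of a bounded group on any UMD space is weakly of bounded $q$-variation for all $q>4$ (Corollary \ref{cor:stone}).

For operator-valued symbols we find the exact threshold. Call a Banach space $E\hookrightarrow\calL(X,Y)$ an \emph{$\calR$-bounded space of operators} if its unit ball is $\calR$-bounded, and denote the $\calR$-bound by $\calR(E)$. Measuring the variation in such a space is the hypothesis of \cite{HP} mentioned above.

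\begin{theorem}\label{thm:main}
Let $d\ge1$, $a\in(1,2]$ and $s\in[1,\infty)$.
\begin{enumerate}
\item[(i)] Suppose that $s'>(d+1)a'$. Let $X$ and $Y$ be UMD spaces and let $E\hookrightarrow\calL(X,Y)$ be an $\calR$-bounded space of operators with Fourier type $a$. Then for all $p\in(1,\infty)$ and $m\in V^s(\R^d;E)$,
\[
\|T_m\|_{\calL(L^p(\R^d;X),L^p(\R^d;Y))}\lesssim\calR(E)\,\|m\|_{V^s(\R^d;E)}.
\]
\item[(ii)] Suppose that $s'<(d+1)a'$. Then there are UMD spaces $X,Y$, an $\calR$-bounded space of operators $E\hookrightarrow\calL(X,Y)$ isometric to $\ell^a$, and an $m\in V^s(\R^d;E)$ such that $T_m$ is unbounded from $L^p(\R^d;X)$ to $L^p(\R^d;Y)$ for every $p\in(1,\infty)$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:scalar}(i) is the case $E=\C I$, $a=2$. Part (i) needs no interpolation structure, no prescribed type or cotype of $X$ and $Y$, and no property $(\alpha)$, although for $d\ge2$ the operators are of multi-parameter type. Letting $a\downarrow1$ in (ii) shows that without a condition on $E$ no $s>1$ works for all UMD spaces.

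These results have some limits. We do not decide the case $s'=(d+1)a'$, and for scalar symbols we do not close the gap in Theorem \ref{thm:scalar}. Our estimates are unweighted and concern the global variation. They do not contain \cite[Theorem 5.1]{DLV}, where the variation is measured in the operator norm.

\subsection{Methodology}
We use neither Rubio de Francia's inequality nor Carleson's theorem. Consider a scalar step function $m$ on $\R$ with $|m|\le1$ and $N$ jumps, and fix unit vectors $f$ and $g$.

First, for each $n$ there is a generalized arithmetic progression $\Gamma$ of rank $2n$, depending on $f$ and $g$, such that $|\langle T_{\one_I}f,g\rangle|\lesssim1/n$ for every interval $I$ missing $\Gamma$. This statement and its greedy proof are modelled on Chang's lemma \cite{Ch}. It lets us move all jumps of $m$ into $\Gamma$ at a cost $N/n$.

Second, a symbol with jumps in $\Gamma$ has multiplier norm $\lesssim n\sqrt N\log N$. A single spatial scale contributes $\sqrt N$, and an entropy argument shows that effectively only $n\log N$ scales occur. (For scalar multi-frequency estimates in terms of the number of frequencies, see \cite{Ber,NOT}.) The choice $n\approx N^{1/4}$ gives the bound $N^{3/4}\log N$, which corresponds to $s=4/3$.

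For the lower bounds we choose the jumps at random and build a space adapted to them. It is an iterated twisted sum, in the spirit of \cite{KP}. Twisted sums of UMD spaces need not be UMD \cite{Ka}. Ours are, thanks to a restricted isometry estimate for the random frequencies.

\subsection{Organization}
Section \ref{sec:prelim} collects preliminaries. Sections \ref{sec:chang} and \ref{sec:entropy} contain the two steps of the upper bound, and Section \ref{sec:twisted} constructs the spaces for the lower bound. Theorems \ref{thm:scalar} and \ref{thm:main} are proved in Section \ref{sec:main}. We close with open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Banach spaces are complex and dualities are bilinear. We put $e(t)=e^{2\pi it}$, $\widehat f(\xi)=\int e(-\xi\cdot x)f(x)\dd x$ and $\check m=\mathcal F^{-1}m$. The exponent conjugate to $p$ is $p'$, and $(\varepsilon_k)$ denotes independent random signs. A \emph{box} is a product of bounded intervals, and $S_R=T_{\one_R}$. The space $\mathcal S_c(\R^d;X)$ of Schwartz functions with compactly supported Fourier transform is dense in $L^p(\R^d;X)$ for $p<\infty$. A \emph{progression of rank $n$ and size $K$} is a set
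\[
\Gamma=\{k_1\gamma_1+\dots+k_n\gamma_n:\ k_i\in\Z,\ |k_i|\le K\},\qquad\gamma_1,\dots,\gamma_n\in\R .
\]
Implicit constants may depend on $d$, on the exponents, and on the UMD and Fourier type constants of the given spaces.

\subsection{UMD spaces and $\calR$-boundedness}
We refer to \cite{HNVW1,HNVW2} for these notions. A family $\mathcal T\subseteq\calL(X,Y)$ is \emph{$\calR$-bounded} if $\E\|\sum\varepsilon_kT_kx_k\|\le C\,\E\|\sum\varepsilon_kx_k\|$ for all finite sequences $T_k\in\mathcal T$ and $x_k\in X$. Any other finite moment may be used, and the pointwise extensions to $L^p$ are again $\calR$-bounded.

Let $X$ be UMD and $p\in(1,\infty)$. Then $X^*$ and $L^p(\R^d;X)$ are UMD. On $L^p(\R^d;X)$ the operators $S_R$, with $R$ a product of intervals, form an $\calR$-bounded family. A scalar symbol depending on one variable has multiplier norm $\lesssim\|m\|_{V^1}$.

Let $\calH$ be the Hilbert transform. If $Z$ is UMD, $u\in L^\infty(\R;Z)$ has compact support and $A\subseteq\R$ is measurable, then
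\begin{equation}\label{eq:sparse}
\int_A\|\calH u(x)\|\dd x\lesssim\int_\R\sup_{I\ni x}\Big(\frac{|A\cap I|}{|I|}\cdot\frac1{|I|}\int_I\|u\|\Big)\dd x .
\end{equation}
Indeed, the sparse domination theorem \cite{Le,Lo} gives $\|\calH u\|\lesssim\sum_{I\in\mathcal I}\one_I|I|^{-1}\int_I\|u\|$ a.e., where the intervals $I\in\mathcal I$ contain pairwise disjoint sets of measure $\gtrsim|I|$. Integrating over $A$ gives \eqref{eq:sparse}.

\subsection{Fourier type}
A space $E$ has \emph{Fourier type} $a\in[1,2]$ if $\mathcal F\colon L^a(\R^d;E)\to L^{a'}(\R^d;E)$ is bounded. This does not depend on $d$. Hilbert spaces have Fourier type $2$, and $\ell^a$ has Fourier type $a$; see \cite[Section 2.4]{HNVW1}.

\subsection{The function spaces $V^s$}\label{ss:V}
For $s\in[1,\infty)$ let $V^s(\R;E)$ be the Banach space with norm
\[
\|m\|_{V^s}=\sup_\xi\|m(\xi)\|_E+\sup_{\xi_0<\dots<\xi_n}\Big(\sum_{k=1}^n\|m(\xi_k)-m(\xi_{k-1})\|_E^s\Big)^{1/s},
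\]
and define inductively $V^s(\R^d;E)=V^s(\R;V^s(\R^{d-1};E))$. This space contains every compactly supported function whose mixed increments over disjoint half-open boxes have uniformly bounded $\ell^s$-norm.

We use \cite[Lemma 2]{CRS} in the form of \cite[Lemma 4.3]{ALV}. If $s<t<\infty$, every $m\in V^s(\R;E)$ is a sum $\sum_k\lambda_km_k$ with $\sum|\lambda_k|\lesssim\|m\|_{V^s}$, where each $m_k$ is an \emph{atom} $\sum_Ic_I\one_I$ with disjoint intervals $I$ and $\sum_I\|c_I\|^t\le1$. This yields an inequality of Young type.

\begin{lemma}\label{lem:young}
Let $1<q<s'$. For $\phi\in C_c(\R^d;E^*)$ let $[\phi]_q$ be the supremum of $(\sum_R\|\int_R\phi\|^q)^{1/q}$ over all finite families of disjoint boxes. Then
\[
\Big|\int_{\R^d}\langle m(\xi),\phi(\xi)\rangle\dd\xi\Big|\lesssim\|m\|_{V^s(\R^d;E)}[\phi]_q .
\]
\end{lemma}
\begin{proof}
We argue by induction on $d$, starting from the trivial case $d=0$. It suffices to consider an atom $m=\sum_I\one_I(\xi_1)c_I$ with $\sum_I\|c_I\|_{V^s(\R^{d-1};E)}^{q'}\le1$. Put $\phi_I=\int_I\phi(\xi_1,\cdot)\dd\xi_1$. By the induction hypothesis the integral is bounded by a constant times
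$\sum_I\|c_I\|_{V^s}[\phi_I]_q\le(\sum_I[\phi_I]_q^q)^{1/q}\le[\phi]_q$.
\end{proof}

\section{A Chang type lemma for UMD spaces}\label{sec:chang}

In this section and the next, $X$ and $Y$ are UMD spaces, $p\in(1,\infty)$ and $Z=L^p(\R^d;X)$. We work in the first coordinate; the others are treated identically. Let $U(t)f(x)=f(x_1-t,x_2,\dots,x_d)$, and for an interval $I$ write $S_I=S_{I\times\R^{d-1}}$.

We first prove a Littlewood--Paley inequality for additively independent intervals. Random walks are used to produce multipliers in a similar way in \cite{BB}.

\begin{lemma}\label{lem:LP}
There is an absolute constant $C_0\in\mathbb N$ with the following property. Let $n\ge2$, $K=C_0n^6$ and $I_k=(\xi_k,\xi_k+\ell_k)$, where $0<\ell_1\le\dots\le\ell_n$. Put
\begin{equation}\label{eq:Omega}
\Omega_k=\Big\{\sum_{j\le k}n_j\xi_j:\ n_j\in\Z,\ |n_j|\le K\Big\}+[-K\ell_k,K\ell_k],
\end{equation}
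and suppose that $I_{k+1}\cap\Omega_k=\emptyset$ for $1\le k<n$. Then
\[
\E\Big\|\sum_{k=1}^n\varepsilon_kS_{I_k}f\Big\|_Z\lesssim\|f\|_Z,\qquad f\in Z,
\]
with a constant independent of $n$ and of the intervals.
\end{lemma}
\begin{proof}
With $\sinc t=\sin(\pi t)/(\pi t)$, let $\mu_k$ be the probability measure with density proportional to
\[
w_k(t)=\sinc(\ell_kt)^{2K}\prod_{j\le k}\cos(\pi\xi_jt)^{2K}.
\]
Then $\widehat\mu_k$ vanishes outside $\Omega_k$. All factors have nonnegative Fourier transforms. Moreover, the mean value of $\cos^{2K}$ and the integral of $\sinc^{2K}$ are both at least $(2K+1)^{-1}$. Hence $\int w_k\ge(2K+1)^{-n-1}\ell_k^{-1}$. Let
\[
B_k=\{t:\ |\ell_kt|\le n^{-2}\text{ and }\dist(\xi_jt,\Z)\le n^{-2}\text{ for all }j\le k\}.
\]
Outside $B_k$ we have $w_k(t)\le e^{-c(K-1)/n^4}\sinc(\ell_kt)^2$ with an absolute $c>0$. Thus, for $C_0$ large,
\[
\mu_k(\R\setminus B_k)\le(2K+1)^{n+1}e^{-c(K-1)/n^4}\le n^{-2}.
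\]
For $t\in B_k$ and $j\le k$, the function $\xi\mapsto(e(-t\xi)-1)\one_{I_j}(\xi)$ has $V^1$-norm $\lesssim n^{-2}$. If $t_1,\dots,t_n$ are independent random variables with laws $\mu_1,\dots,\mu_n$, it follows that
\begin{equation}\label{eq:almost}
\E\|(U(t_k)-I)S_{I_j}f\|\lesssim n^{-2}\|f\|,\qquad j\le k .
\end{equation}

Put $s_k=t_1+\dots+t_k$ and $P_k=\E U(t_k)$. Consider the $Z$-valued martingale
\[
f_k=\E\big(U(s_n)f\,\big|\,t_1,\dots,t_k\big)=U(s_k)P_{k+1}\cdots P_nf,
\]
with differences $d_0=f_0$ and $d_k=f_k-f_{k-1}$. The symbol of $P_k$ is $\widehat\mu_k$, so $S_{I_{k+1}}P_k=0$. Therefore $S_{I_k}d_{k-1}=S_{I_k}f_{k-1}$ for $1\le k\le n$. By \eqref{eq:almost} and telescoping,
\[
\E\|U(s_n)S_{I_k}f-U(s_{k-1})S_{I_k}f\|\lesssim n^{-1}\|f\|.
\]
Conditioning on $t_1,\dots,t_{k-1}$ gives the same bound for $S_{I_k}f_{k-1}-U(s_{k-1})S_{I_k}f$, and hence for $U(s_n)S_{I_k}f-S_{I_k}d_{k-1}$. Since $U(s_n)$ is an isometry,
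\[
\E\Big\|\sum_k\varepsilon_kS_{I_k}f\Big\|\lesssim\|f\|+\E\Big\|\sum_k\varepsilon_kS_{I_k}d_{k-1}\Big\|\lesssim\|f\|+\E\Big\|\sum_k\varepsilon_kd_{k-1}\Big\|\lesssim\|f\|.
\]
Here we used the $\calR$-boundedness of the $S_I$ and then the UMD property of $Z$.
\end{proof}

\begin{proposition}\label{prop:chang}
Let $\mathcal T\subseteq\calL(X,Y)$ have $\calR$-bound at most $1$. Let $f\in\mathcal S_c(\R^d;X)$ and $g\in\mathcal S_c(\R^d;Y^*)$ with $\|f\|_p,\|g\|_{p'}\le1$, and put
\[
\omega(I)=\sup\{|\langle cS_{I\times R}f,g\rangle|:\ c\in\mathcal T,\ R\subseteq\R^{d-1}\text{ a box}\},
\]
where $R$ is omitted if $d=1$. For every $n\ge2$ there is a progression $\Gamma$ of rank $2n$ and size $2C_0n^6$ such that $\omega(I)\lesssim1/n$ for every bounded open interval $I$ disjoint from $\Gamma$.
\end{proposition}
\begin{proof}
Let $\alpha=C_1/n$ with $C_1$ to be chosen, and put $\Omega_0=\emptyset$. Given $\Omega_{k-1}$, let $I_k=(\xi_k,\xi_k+\ell_k)$ be a shortest open interval disjoint from $\Omega_{k-1}$ with $\omega(I_k)\ge\alpha$, and define $\Omega_k$ by \eqref{eq:Omega}. If there is no such interval, we stop. The minimal length is attained and positive, because $\omega(I)$ is Lipschitz in the endpoints of $I$ and depends only on the part of $I$ in a fixed bounded interval. By induction, $\ell_k$ and $\Omega_k$ are non-decreasing in $k$.

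Suppose that $n$ intervals are selected. Choose operators $T_k=\theta_kc_kS_{\R\times R_k}$, with $|\theta_k|=1$ and $c_k\in\mathcal T$, such that $\langle T_kS_{I_k}f,g\rangle\ge\alpha/2$. Such operators form an $\calR$-bounded family. Lemma \ref{lem:LP}, applied to $f$ and to $g(-\,\cdot)$, gives
\[
\frac{C_1}2\le\E\Big\langle\sum_k\varepsilon_kT_kS_{I_k}f,\ \sum_k\varepsilon_kS_{-I_k}g\Big\rangle\lesssim1 .
\]
So for $C_1$ large, fewer than $n$ intervals are selected.

Let $\Gamma$ be the progression of size $2K$ generated by the numbers $\xi_k$ and $\ell_k/2$, padded with zeros. Each $\Omega_k$ is a union of closed intervals of length $\ell_k/2$ with endpoints in $\Gamma$. Let $I$ be a bounded open interval disjoint from $\Gamma$. If $I$ meets no $\Omega_k$, then $\omega(I)<\alpha$ because the selection stopped. Otherwise let $k$ be minimal with $I\cap\Omega_k\ne\emptyset$. Then $|I|\le\ell_k/2$ and $I\cap\Omega_{k-1}=\emptyset$, so $\omega(I)<\alpha$ by the minimality of $\ell_k$.
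\end{proof}

\section{Multi-frequency Hilbert transforms of small rank}\label{sec:entropy}

The next lemma makes precise that a partition into $M$ sets changes its local distribution at only $\log M$ scales on average.

\begin{lemma}\label{lem:entropy}
Let $A_1,\dots,A_M$ be a measurable partition of $[0,\rho)$ and put $p_I(i)=|A_i\cap I|/|I|$. There are numbers $\lambda_{I,i}\ge0$, indexed by countably many intervals $I$ and by $i\le M$, such that $\lambda_{I,i}=0$ if $A_i\cap I=\emptyset$, $\sum_{I,i}\lambda_{I,i}\lesssim\rho\log(2M)$, and for all $i,j$,
\[
\int_\R\sup_{I\ni x}p_I(i)p_I(j)\dd x\le\sum_I\big(\lambda_{I,i}\,p_I(j)+\lambda_{I,j}\,p_I(i)\big).
\]
\end{lemma}
\begin{proof}
By scaling we may take $\rho=1$. The supremum over $|I|>1$ is at most $|A_i||A_j|\min\{1,\dist(x,[0,1])^{-2}\}$, which is accounted for by $\lambda_{[0,1),i}=C|A_i|$. Every other interval lies in an interval at most six times as long from one of three shifted dyadic systems. It therefore suffices to treat the supremum over the dyadic subintervals of $J$, for each of at most six intervals $J$ of length $8$.

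If $I_\pm$ are the halves of $I$, write $p_{I_\pm}(i)=p_I(i)(1\pm\delta_I(i))$ with $|\delta_I(i)|\le1$, where $\delta_I(i)=0$ if $p_I(i)=0$. We have $(1+\delta)\log(1+\delta)+(1-\delta)\log(1-\delta)\ge\delta^2$. Hence $\Phi(I)=|I|\,p_I(i)\log p_I(i)$ satisfies
\[
\Phi(I_+)+\Phi(I_-)-\Phi(I)\ge\tfrac12|I|\,p_I(i)\delta_I(i)^2 .
\]
Telescoping and using $\Phi\le0$, we obtain
\begin{equation}\label{eq:ent}
\sum_i\sum_{I\subseteq J}|I|\,p_I(i)\delta_I(i)^2\le2|J|\sum_ip_J(i)\log\frac1{p_J(i)}\le2|J|\log(M+1).
\end{equation}

Now fix $i,j$ and regard $J$ as a probability space. For $x$ in an interval $I$ of generation $k$, put $W_k(x)=p_I(i)p_I(j)$, $\delta_k(x)=\delta_I(i)$ and $\delta_k'(x)=\delta_I(j)$. Then
\[
W_{k+1}-W_k=\pm W_k(\delta_k+\delta'_k)+W_k\delta_k\delta_k'\qquad\text{on }I_\pm .
\]
Let $W^*=\sup_kW_k\le1$ and $V=\sum_kW_k(\delta_k^2+\delta_k'^2)$. The first terms on the right are martingale differences with square function at most $(2W^*V)^{1/2}$. Davis' inequality gives
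\[
\E W^*\le W_0+C(\E W^*)^{1/2}(\E V)^{1/2}+\E V,
\]
so that $\E W^*\lesssim W_0+\E V$. In other words,
\[
\int_JW^*\lesssim|J|\,p_J(i)p_J(j)+\sum_{I\subseteq J}|I|\,p_I(i)p_I(j)\big(\delta_I(i)^2+\delta_I(j)^2\big).
\]
By \eqref{eq:ent}, the weights $\lambda_{I,i}=C|I|\,p_I(i)(\delta_I(i)^2+\one_{\{I=J\}})$ have the required properties.
\end{proof}

Let $\calH_\gamma$ be the operator on $Z$ with symbol $-i\sgn(\xi_1-\gamma)$. Let $\mathcal P$ be the set of countable convex combinations of normalized Lebesgue measures on intervals containing $0$.

\begin{proposition}\label{prop:multi}
Let $\Gamma$ be a progression of rank $n$ and size $K\ge1$, let $\eta\in(0,\frac12]$ and put $h=n\log(nK/\eta)$. There are measures $\nu_\rho\in\mathcal P$, $\rho\in\mathbb N$, such that for all $(f_\gamma)_{\gamma\in\Gamma}$ in $Z$,
\[
\Big\|\sum_{\gamma\in\Gamma}\calH_\gamma f_\gamma\Big\|\lesssim h\,\liminf_{\rho\to\infty}\int_\R\Big\|\sum_{\gamma\in\Gamma}e(\gamma t)f_\gamma\Big\|\dd\nu_\rho(t)+h\eta\sum_{\gamma\in\Gamma}\|f_\gamma\| .
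\]
\end{proposition}
\begin{proof}
We begin with the transference argument of \cite{CW}. Fix $g\in Z^*$ of norm one. For bounded scalar functions $\psi,\phi$ and $z\in Z$, put
\[
B_\rho(\psi,\phi,z)=\frac1\rho\int_0^\rho\psi(x)\big\langle U(x)\,\calH\big[\one_{[0,\rho)}\phi\,U(-\,\cdot)z\big](x),g\big\rangle\dd x .
\]
Since $Z$ is UMD, $|B_\rho(\psi,\phi,z)|\lesssim\|\psi\|_\infty\|\phi\|_\infty\|z\|$. As $\rho\to\infty$,
\begin{equation}\label{eq:transfer}
B_\rho(e(\gamma\,\cdot),e(-\gamma\,\cdot),z)=\mathrm{p.v.}\!\int_{-\rho}^\rho\Big(1-\frac{|t|}\rho\Big)e(\gamma t)\langle U(t)z,g\rangle\frac{\mathrm dt}{\pi t}\longrightarrow\langle\calH_\gamma z,g\rangle .
\end{equation}
The convergence is clear for Schwartz functions $z,g$, and follows in general by density.

Let $\gamma_1,\dots,\gamma_n$ generate $\Gamma$. Divide $\R/\Z$ into $\lceil2\pi nK/\eta\rceil$ equal arcs, and classify $x\in[0,\rho)$ by the arcs containing $\gamma_1x,\dots,\gamma_nx$. This gives a partition into nonempty sets $A_1,\dots,A_M$ with $\log(2M)\lesssim h$. On each $A_i$, every $e(\gamma\,\cdot)$ with $\gamma\in\Gamma$ oscillates by at most $\eta$.

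Pick $x_i\in A_i$, and write $P(t)=\sum_\gamma e(\gamma t)f_\gamma$ and $\Delta=\eta\sum_\gamma\|f_\gamma\|$. Up to an error $O(\Delta)$,
\[
\sum_\gamma B_\rho(e(\gamma\,\cdot),e(-\gamma\,\cdot),f_\gamma)\quad\text{equals}\quad\sum_{i,j}B_\rho\big(\one_{A_i},\one_{A_j},P(x_i-x_j)\big).
\]
By \eqref{eq:sparse} and Lemma \ref{lem:entropy}, the last sum is bounded by a constant times
\[
\frac1\rho\sum_{I,i}\lambda_{I,i}\sum_{\pm}\sum_jp_I(j)\,\|P(\pm(x_i-x_j))\| .
\]
If $\lambda_{I,i}\ne0$, pick $x_{I,i}\in A_i\cap I$. Then
\[
\sum_jp_I(j)\|P(\pm(x_i-x_j))\|\le\frac1{|I|}\int_{\pm(x_{I,i}-I)}\|P(t)\|\dd t+2\Delta .
\]
The intervals $\pm(x_{I,i}-I)$ contain $0$. Let $\nu_\rho$ be the convex combination of their normalized Lebesgue measures with weights proportional to $\lambda_{I,i}$. It depends on neither $g$ nor $(f_\gamma)$. Since $\sum\lambda_{I,i}\lesssim\rho h$, the result follows from \eqref{eq:transfer}.
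\end{proof}

\section{UMD twisted sums}\label{sec:twisted}

This section is independent of the previous two and prepares the counterexamples.

\subsection{Martingale bounded families}
All martingales here are finite Paley--Walsh martingales starting at $0$. Their differences have the form $df_k=\varepsilon_k\varphi_k(\varepsilon_1,\dots,\varepsilon_{k-1})$, so $\|df_k\|$ is known at time $k-1$. For $\calB\subseteq\calL(Z_0,Z_1)$, let $\beta(\calB)$ be the least constant such that every transform $f'=\sum_kB_k\,df_k$ with $B_k\in\calB$ satisfies $\|f'\|_{L^2}\le\beta(\calB)\|f\|_{L^2}$. Thus $\beta_Z=\beta(\{\pm I_Z\})$ is the UMD constant of $Z$. The $\calR$-bound of $\calB$ is $\lesssim\beta(\calB)$, and by duality $\beta(\calB^*)\le2\beta(\calB)$. For Hilbert spaces, $\beta(\calB)=\sup_{B\in\calB}\|B\|$.

By Burkholder's extrapolation method \cite{Bu} (see also \cite[Section 3.5]{HNVW1}), $\beta(\calB)$ is comparable to the best constant in each of the estimates
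\begin{equation}\label{eq:extrap}
L^\tau\to L^\tau\ \ (1<\tau<\infty),\qquad L^1\to L^{1,\infty},\qquad L^\infty\to L^{1,\infty}
\end{equation}
for these transforms. We recall why the last one, with constant $b$, suffices. Start $f$ when $\|f'_k\|>\lambda$, and stop it when $\|f_k'\|>3\lambda$ or $\|f_k\|+\|df_{k+1}\|>3\delta\lambda$. The result is bounded by $6\delta\lambda$. Applying the estimate on each atom at the starting time gives, for the maximal functions and $2b\delta<1$,
\[
\mathbb P\big((f')^*>3\lambda,\ f^*\le\delta\lambda\big)\le6b\delta\,\mathbb P\big((f')^*>\lambda\big).
\]
This good-$\lambda$ inequality implies the $L^\tau$-estimates.

\subsection{The construction}
Fix a finite set $F$ and numbers $L\ge1$ and $\tau\in(1,2]$, and put $\kappa=L^{1/\tau'}$. Let $G$ and $Z$ be Banach spaces, and write $\|v\|_q$ for the $\ell^q(F;G)$-norm of $v\in G^F$. Call a linear map $\Lambda\colon G^F\to Z$ \emph{admissible} if
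\[
\|\Lambda v\|\le\|v\|_1+L\|v\|_\infty,\qquad v\in G^F .
\]
For such $\Lambda$, let $Z_\Lambda$ be the space $G^F\times Z$ with the norm
\[
\|(v,z)\|=\kappa\|v\|_\tau+\inf_{u\in G^F}\big\{\|u\|_1+L\|v-u\|_\infty+\|z-\Lambda u\|\big\}.
\]
Admissibility and the triangle inequality show that for \emph{every} $u\in G^F$,
\begin{equation}\label{eq:anyu}
\|z-\Lambda u\|\le\|(v,z)\|+\|u\|_1+L\|v-u\|_\infty .
\end{equation}
Write $\delta_x=\one_{\{x\}}$. Taking $u=v$ gives
\begin{equation}\label{eq:points}
\|(c\delta_x,\Lambda(c\delta_x))\|\le2\kappa\|c\|,\qquad c\in G,\ x\in F .
\end{equation}
For $z^*\in Z^*$ define $\iota z^*\in Z_\Lambda^*$ by $\iota z^*(v,z)=\langle z,z^*\rangle$. From the definition of the norm and \eqref{eq:points},
\begin{equation}\label{eq:iota}
\max\big\{\|z^*\|,(2\kappa)^{-1}\|\Lambda^*z^*\|_\infty\big\}\le\|\iota z^*\|\le\max\big\{\|z^*\|,\|\Lambda^*z^*\|_\infty\big\}.
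\end{equation}
The point of the next lemma is that its bounds depend on neither $F$ nor $L$.

\begin{lemma}\label{lem:twisted}
Let $\Lambda_i\colon G_i^F\to Z_i$, $i=0,1$, be admissible, and let $\mathcal J\subseteq\calL(G_0,G_1)$ and $\calB\subseteq\calL(Z_0,Z_1)$. Let $\mathcal C$ consist of the operators
\[
J\oplus B\colon(Z_0)_{\Lambda_0}\to(Z_1)_{\Lambda_1},\qquad(v,z)\mapsto(Jv,Bz),
\]
where $(Jv)(x)=J_xv(x)$ with $J_x\in\mathcal J$, $B\in\calB$ and $B\Lambda_0=\Lambda_1J$. Then $\beta(\mathcal C)$ is bounded in terms of $\tau$, $\beta(\mathcal J)$ and $\beta(\calB)$. In particular, $\beta_{Z_\Lambda}$ is bounded in terms of $\tau$, $\beta_G$ and $\beta_Z$.
\end{lemma}
\begin{proof}
We verify the last estimate in \eqref{eq:extrap}. Let $(v_k,z_k)_{k=0}^n$ be a martingale with $\|(v_n,z_n)\|\le1$, and let $(v_k',z_k')$ be its transform by operators $J_k\oplus B_k\in\mathcal C$. Put $w(x)=\max_k\|v_k(x)\|+\max_k\|v_k'(x)\|$. Doob's inequality and the $L^\tau$-estimate for $\mathcal J$, applied for each $x$ separately, give
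\begin{equation}\label{eq:w}
\E(\kappa\|w\|_\tau)^\tau\lesssim\E(\kappa\|v_n\|_\tau)^\tau\le1 .
\end{equation}
For each $x\in F$, let $\sigma_x$ be the first $k<n$ with
\[
\|v_k(x)\|+\|v_k'(x)\|+\|dv_{k+1}(x)\|+\|dv'_{k+1}(x)\|>1/L,
\]
and let $\sigma_x=n$ if there is none. This is a stopping time. Put
\[
u(x)=v_n(x)-v_{\sigma_x}(x),\qquad u'(x)=v'_n(x)-v'_{\sigma_x}(x).
\]
Then $L\|v_n-u\|_\infty\le1$ and $L\|v'_n-u'\|_\infty\le1$. If $\sigma_x<n$, then $3Lw(x)>1$. Since $L^{\tau-1}=\kappa^\tau$,
\[
\|u\|_1+\|u'\|_1\le2\sum_xw(x)\one_{\{3Lw(x)>1\}}\le6(\kappa\|w\|_\tau)^\tau .
\]
By \eqref{eq:w} and \eqref{eq:anyu}, the functions $\|u\|_1$, $\|u'\|_1$ and $\|z_n-\Lambda_0u\|$ all have expectation $\lesssim1$.

The martingale differences of $u$ are $du_k(x)=\one_{\{\sigma_x<k\}}dv_k(x)$, and likewise for $u'$. Hence $du_k'=J_k\,du_k$. As $B_k\Lambda_0=\Lambda_1J_k$, the function $z'_n-\Lambda_1u'$ is the transform of $z_n-\Lambda_0u$ by $(B_k)$. By \eqref{eq:extrap} it has weak $L^1$-norm $\lesssim1$. The proof is completed by the inequality
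\[
\|(v_n',z_n')\|\le\kappa\|w\|_\tau+\|u'\|_1+1+\|z_n'-\Lambda_1u'\| .\qedhere
\]
\end{proof}

Applying the lemma twice, with a duality in between, gives a factorization result. We identify $c\in G$ with the operator $\lambda\mapsto\lambda c$ in $\calL(\C,G)$, so that $\beta(\calB)$ is defined for $\calB\subseteq G$.

\begin{proposition}\label{prop:factor}
Let $G$ be a UMD space and $\calB\subseteq G$ with $\beta(\calB)<\infty$. Let $H$ be a Hilbert space and $c\mapsto D_c$ a linear contraction from $G$ to $\calL(H)$. Suppose that $\phi_x\in H$ and $\psi_y\in H^*$, for $x,y\in F$, satisfy:
\begin{enumerate}
\item[(a)] $|\langle D_c\phi_x,\psi_y\rangle|\le\|c\|$ for all $c,x,y$;
\item[(b)] the maps $v\mapsto\sum v(x)\phi_x$ and $v\mapsto\sum v(y)\psi_y$ on $\C^F$, and the maps $v\mapsto\sum D_{v(x)}\phi_x$ and $v\mapsto\sum D_{v(y)}^*\psi_y$ on $G^F$, are admissible.
\end{enumerate}
Then there are Banach spaces $X,Y$, a linear injection $c\mapsto C_c$ of $G$ into $\calL(X,Y)$, and vectors $f_x\in X$, $g_y\in Y^*$ of norm at most $2\kappa$, such that
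\[
\langle C_cf_x,g_y\rangle=\langle D_c\phi_x,\psi_y\rangle .
\]
The constants $\beta_X$, $\beta_Y$ and $\beta(\{C_c:c\in\calB\})$ are bounded in terms of $\tau$, $\beta_G$ and $\beta(\calB)$.
\end{proposition}
\begin{proof}
Let $J_c\colon\C^F\to G^F$ be coordinatewise multiplication by $c$. Define $\Lambda_0v=\sum v(y)\psi_y$ on $\C^F$ and $\Lambda_1v=\sum D^*_{v(y)}\psi_y$ on $G^F$. Put $W_i=(H^*)_{\Lambda_i}$, with the associated maps $\iota_i\colon H\to W_i^*$. Since $D_c^*\Lambda_0=\Lambda_1J_c$, Lemma \ref{lem:twisted} applies to $A_c=J_c\oplus D_c^*\colon W_0\to W_1$ for $c\in\calB$. Note that $A_c^*\iota_1=\iota_0D_c$. Next define
\[
\Lambda_2v=\iota_1\sum_xv(x)\phi_x\quad(v\in\C^F),\qquad\Lambda_3v=\iota_0\sum_xD_{v(x)}\phi_x\quad(v\in G^F).
\]
These maps are admissible by (a), (b) and \eqref{eq:iota}, and $A_c^*\Lambda_2=\Lambda_3J_c$. Put
\[
X=(W_1^*)_{\Lambda_2},\qquad Y=(W_0^*)_{\Lambda_3},\qquad C_c=J_c\oplus A_c^* .
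\]
A second application of Lemma \ref{lem:twisted} gives the bounds on the constants.

By \eqref{eq:points}, the vectors $f_x=(\delta_x,\iota_1\phi_x)\in X$ and $w_y=(\delta_y,\psi_y)\in W_0$ have norm at most $2\kappa$. Regard $w_y$ as a functional on $W_0^*$ and let $g_y=\iota w_y\in Y^*$. By (a) we have $\|\Lambda_3^*w_y\|_\infty\le1$, so $\|g_y\|\le2\kappa$ by \eqref{eq:iota}. Finally, $\langle C_cf_x,g_y\rangle=(\iota_0D_c\phi_x)(w_y)=\langle D_c\phi_x,\psi_y\rangle$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Fourier multipliers on $L^p$-spaces}
We start with a quantitative form of Theorem \ref{thm:main}(i).

\begin{theorem}\label{thm:boxes}
Let $X,Y$ be UMD spaces and let $E\hookrightarrow\calL(X,Y)$ be an $\calR$-bounded space of operators with Fourier type $a\in(1,2]$. Put $q_0=(d+1)a'$. Let $m=\sum_{j=1}^Nc_j\one_{R_j}$, where $N\ge2$, the $R_j\subseteq\R^d$ are disjoint boxes and $\|c_j\|_E\le1$. Then for $p\in(1,\infty)$,
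\[
\|T_m\|_{\calL(L^p(\R^d;X),L^p(\R^d;Y))}\lesssim\calR(E)\,N^{1-1/q_0}(\log N)^d .
\]
\end{theorem}
\begin{proof}
Assume that $\calR(E)=1$, and that the boxes are products of intervals $[\alpha,\alpha')$. Fix $f,g$ as in Proposition \ref{prop:chang} and let $n=\lceil N^{1/q_0}\rceil$. Apply that proposition in each coordinate, with $\mathcal T$ the unit ball of $E$, to obtain progressions $\Gamma_1,\dots,\Gamma_d$.

\emph{Step 1: moving the jumps.} Let $\pi_i(\alpha)$ be the point of $\Gamma_i$ nearest to $\alpha$, the smaller one in case of a tie. Replace the $i$-th side $[\alpha,\alpha')$ of each box by $[\pi_i(\alpha),\pi_i(\alpha'))$, successively for $i=1,\dots,d$. Call the resulting symbol $\widetilde m$. The maps $\pi_i$ are non-decreasing, so the new boxes are disjoint and $\|\widetilde m\|_{L^\infty(\R^d;E)}\le1$. Up to null sets, each replacement adds or removes at most two open intervals disjoint from $\Gamma_i$. Therefore
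\begin{equation}\label{eq:round}
|\langle(T_m-T_{\widetilde m})f,g\rangle|\lesssim N/n .
\end{equation}

\emph{Step 2: reduction to one scale.} Since $2\one_{[\alpha,\alpha')}=\sgn(\cdot-\alpha)-\sgn(\cdot-\alpha')$ a.e., we can write
\[
T_{\widetilde m}f=\sum_{\gamma\in\Gamma_1\times\dots\times\Gamma_d}\calH^{(1)}_{\gamma_1}\cdots\calH^{(d)}_{\gamma_d}\,b_\gamma f,\qquad\sum_\gamma\|b_\gamma\|_E\le N,
\]
where the superscript indicates the coordinate. A direct computation gives
$\sum_\gamma b_\gamma e(\gamma\cdot t)=\pi^dt_1\cdots t_d\,\mathcal F^{-1}\widetilde m(t)$.
Apply Proposition \ref{prop:multi} in $L^p(\R^d;Y)$ with $\eta=1/N$, so that $h\lesssim n\log N$, in one coordinate after the other. The measures $\nu_\rho$ do not depend on the functions, so Fatou's lemma yields
\begin{equation}\label{eq:onescale}
\|T_{\widetilde m}f\|_p\lesssim(n\log N)^d\Big(1+\sup_{Q\ni0}\frac1{|Q|}\int_Q|t_1\cdots t_d|\,\|\mathcal F^{-1}\widetilde m(t)\|_E\dd t\Big),
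\end{equation}
the supremum being over boxes containing the origin.

\emph{Step 3: one scale.} Let $Q\ni0$ have side lengths $l_1,\dots,l_d$. Let $\Delta\widetilde m$ be the mixed difference of $\widetilde m$ with step $1/(2l_i)$ in the $i$-th variable. It is bounded by $2^d$ and supported on a set of measure at most $N/|Q|$. On $Q$ we have $|t_i|\le l_i|e(t_i/(2l_i))-1|$. Hence the average in \eqref{eq:onescale} is at most
\[
\int_Q\|\mathcal F^{-1}(\Delta\widetilde m)\|_E\le|Q|^{1/a}\|\mathcal F^{-1}(\Delta\widetilde m)\|_{a'}\lesssim|Q|^{1/a}\|\Delta\widetilde m\|_a\lesssim N^{1/a}.
\]
Together with \eqref{eq:round} and \eqref{eq:onescale}, this gives
\[
|\langle T_mf,g\rangle|\lesssim N/n+(n\log N)^dN^{1/a}\lesssim N^{1-1/q_0}(\log N)^d .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}(i) and \ref{thm:scalar}(i)]
Choose $q\in(q_0,s')$, and let $f,g$ be as above. Define $\phi\in C_c(\R^d;E^*)$ by $\langle c,\phi(\xi)\rangle=\langle c\widehat f(\xi),\widehat g(-\xi)\rangle$, so that $\langle T_mf,g\rangle=\int\langle m,\phi\rangle$. By Theorem \ref{thm:boxes}, any $N\ge2$ disjoint boxes satisfy $\sum_j\|\int_{R_j}\phi\|\lesssim\calR(E)N^{1-1/q_0}(\log N)^d$. So in any family of disjoint boxes, the $N$-th largest of the numbers $\|\int_R\phi\|$ is $\lesssim\calR(E)N^{-1/q_0}\log^d(2N)$. It follows that $[\phi]_q\lesssim\calR(E)$, and Lemma \ref{lem:young} finishes the proof.
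\end{proof}

\subsection{Bounded groups}
Let $(U(t))_{t\in\R}$ now be any bounded $C_0$-group on a UMD space $X$. By \cite{BGM} it has a spectral family. This is a bounded, strongly right-continuous family of projections $(P(\lambda))_{\lambda\in\R}$ such that
\[
\int_\R\widehat m(t)U(t)x\dd t=-\int_\R m'(\lambda)P(\lambda)x\dd\lambda,\qquad m\in C_c^\infty(\R),\ x\in X .
\]
On a Hilbert space, the functions $\langle P(\cdot)x,x^*\rangle$ have bounded variation by Stone's theorem.

\begin{corollary}\label{cor:stone}
For every $q>4$, $x\in X$ and $x^*\in X^*$,
\[
\sup_{\lambda_0<\dots<\lambda_N}\Big(\sum_{j=1}^N|\langle(P(\lambda_j)-P(\lambda_{j-1}))x,x^*\rangle|^q\Big)^{1/q}\lesssim\sup_t\|U(t)\|^2\,\|x\|\|x^*\| .
\]
For each $q\in(1,3)$ this estimate fails for some bounded group on a UMD space.
\end{corollary}
\begin{proof}
Let $m=\sum_jc_j\one_{(\lambda_{j-1},\lambda_j]}$, so that $\|m\|_{V^{q'}}\lesssim\|c\|_{q'}$. Let $m_\delta$ be the convolution of $m$ with a smooth probability density supported in $(0,\delta)$. By transference \cite{CW} and Theorem \ref{thm:main}(i),
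\[
\Big\|\int_\R\widehat m_\delta(t)U(t)x\dd t\Big\|\le\sup_t\|U(t)\|^2\|T_{m_\delta}\|_{\calL(L^2(\R;X))}\|x\|\lesssim\sup_t\|U(t)\|^2\|c\|_{q'}\|x\| .
\]
As $\delta\to0$ the integral tends to $\sum_jc_j(P(\lambda_j)-P(\lambda_{j-1}))x$. The estimate follows by duality. For the last assertion, apply Lemma \ref{lem:young} to the translation group on $L^2(\R;X)$, with $X$ from Theorem \ref{thm:scalar}(ii) for some $s\in(\frac32,q')$.
\end{proof}

\subsection{Sharpness}
We need a one-sided restricted isometry estimate. Such estimates for random Fourier matrices are known \cite{HR,RV}. We give a direct proof by Maurey's empirical method, since our frequencies are not identically distributed.

\begin{lemma}\label{lem:RIP}
Let $r,N\ge2$ be integers and $\widetilde F=\{-2^r,\dots,2^r\}^d$. There are points $\xi_j\in[\frac{j-1}N,\frac{2j-1}{2N}]\times[0,\frac12]^{d-1}$, $1\le j\le N$, such that for all $v\in\C^{\widetilde F}$,
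\begin{equation}\label{eq:RIP}
\sum_{j=1}^N\Big|\sum_{t\in\widetilde F}v(t)e(\xi_j\cdot t)\Big|^2\le C_d\,r(\log N)^2\big(\|v\|_1+N^2\|v\|_\infty\big)^2 .
\end{equation}
\end{lemma}
\begin{proof}
For $\eta=2^{-k}\in[N^{-1/2},1]$ let $n_\eta=\lceil C\eta^{-2}\log N\rceil$, with $C$ a large absolute constant. Consider the averages $P$ of $n_\eta$ functions, each of which is $0$ or a character $\xi\mapsto e(\xi\cdot t)$ with $t\in\widetilde F$. Let $\mathcal A_\eta$ consist of those sets $\{\xi\in[0,1]^d:|P(\xi)|>\eta/2\}$ which have measure at most $17/N$. Then $\log\#\mathcal A_\eta\lesssim rn_\eta$.

Choose the $\xi_j$ independently and uniformly in the stated boxes. For $A\in\mathcal A_\eta$ we have $\sum_j\mathbb P(\xi_j\in A)\le2^dN|A|\lesssim1$, and hence $\E\exp(\#\{j:\xi_j\in A\})\lesssim1$. By a union bound we can fix the $\xi_j$ such that
\begin{equation}\label{eq:count}
\#\{j:\xi_j\in A\}\lesssim rn_\eta\qquad\text{for all $\eta$ and all }A\in\mathcal A_\eta .
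\end{equation}

It suffices to prove \eqref{eq:RIP} for $v\ge0$ with $\|v\|_1+N^2\|v\|_\infty=1$. Put $P_v(\xi)=\sum_tv(t)e(\xi\cdot t)$ and fix $\eta$. Let $P$ be the average of $n_\eta$ independent random functions, each equal to the character of $t$ with probability $v(t)$, and to $0$ otherwise. By Hoeffding's inequality, $\mathbb P(|P(\xi)-P_v(\xi)|\ge\eta/4)\le N^{-3}$ for every $\xi$. So some realization satisfies $|P-P_v|<\eta/4$ at all $\xi_j$, and also outside a subset of $[0,1]^d$ of measure at most $1/N$.

Since $\int_{[0,1]^d}|P_v|^2\le N^{-2}$, the set $\{|P_v|>\eta/4\}$ has measure at most $16/N$. Thus $\{|P|>\eta/2\}$ belongs to $\mathcal A_\eta$, and \eqref{eq:count} gives
\[
\#\{j:|P_v(\xi_j)|\ge\eta\}\lesssim r\eta^{-2}\log N .
\]
Multiply by $\eta^2$ and sum over $\eta$. The indices with $|P_v(\xi_j)|\le2N^{-1/2}$ contribute at most $4$ to \eqref{eq:RIP}.
\end{proof}

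\begin{proof}[Proof of Theorems \ref{thm:main}(ii) and \ref{thm:scalar}(ii)]
We refer to the two statements as the operator case and the scalar case. Put $q=(d+1)a'$ in the first and $q=2d+1$ in the second, so that $s'<q$ in both. Fix $\tau\in(1,2]$ and $\theta\in(0,1)$ such that
\begin{equation}\label{eq:gap}
\frac1{s'}-\frac1q-\frac6{\tau'}-\theta>0 .
\end{equation}
For a large integer $r$, let
\[
N=\lfloor r^q\rfloor,\qquad M=2^r,\qquad F=\{1,\dots,M\}^d,\qquad L=N^2,\qquad\kappa=L^{1/\tau'} .
\]
Take $\xi_1,\dots,\xi_N$ from Lemma \ref{lem:RIP}. All implicit constants below are independent of $r$.

\emph{Step 1: a Hilbert space factorization.} Let $\sigma(t)=\prod_i\sgn(t_i)$ and $\Psi(\zeta)=\sum_{t\in\widetilde F}\sigma(t)e(\zeta\cdot t)$. As a product of conjugate Dirichlet kernels, $\Psi$ satisfies $\|\Psi\|_{L^1([0,1]^d)}\lesssim r^d$. Choose $\Theta_0=Cr(\log N)^2$ at least as large as the constant in \eqref{eq:RIP}, and $\Theta_1=Cr^d\ge\|\Psi\|_1$, with $C\ge1$. Put $\Theta=\Theta_0\Theta_1$.

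Let $H=L^2([0,1]^d,\Theta_1^{-1}|\Psi|\dd\zeta;\ell^2_N)$, identified bilinearly with its dual, and define
\[
\phi_x(\zeta)=\Theta_0^{-1/2}\big(e((\xi_j+\zeta)\cdot x)\big)_{j=1}^N,\qquad\psi_y=\frac1{2\kappa}\,\frac{\Psi}{|\Psi|}\,\overline{\phi_y}.
\]
The maps $v\mapsto\sum v(x)\phi_x$ and $v\mapsto\sum v(y)\psi_y$ are admissible, by \eqref{eq:RIP} applied for each $\zeta$. For $c\in\C^N$ let $\operatorname{diag}(c)$ act on $\ell^2_N$, and hence on $H$. Then
\begin{equation}\label{eq:matrix}
\langle\operatorname{diag}(c)\phi_x,\psi_y\rangle=\frac{\sigma(y-x)}{2\kappa\Theta}\sum_{j=1}^Nc_j\,e(\xi_j\cdot(x-y)).
\end{equation}

The boxes $R_j=\xi_j+[0,\frac1{2N})^d\subseteq[0,1]^d$ have disjoint first sides. Consequently any $m=\sum_jc_j\one_{R_j}$ with coefficients of norm one satisfies $\|m\|_{V^s}\lesssim N^{1/s}$. Moreover,
\[
\check m(t)=\chi(t)\sum_jc_je(\xi_j\cdot t),\qquad\chi(t)=\prod_{k=1}^d\frac{e(t_k/(2N))-1}{2\pi it_k}.
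\]
Since $N$ grows polynomially in $r$, for large $r$ we have
\begin{equation}\label{eq:sum}
\Big|\sum_{x,y\in F}(\chi\sigma)(y-x)\Big|=\Big(\sum_{t=1}^{M-1}(M-t)\frac{1-\cos(\pi t/N)}{\pi t}\Big)^d\gtrsim(Mr)^d\gtrsim\sum_{x,y\in F}|(\chi\sigma)(y-x)| .
\end{equation}
In each case we now construct a symbol $m_r$ of this form, and vectors $f_x,g_y$ of norm at most $2\kappa$, such that
\begin{equation}\label{eq:lower}
\Big|\sum_{x,y\in F}\langle\check m_r(y-x)f_x,g_y\rangle\Big|\gtrsim\frac{N(Mr)^d}{\kappa\Theta}\gtrsim\frac{M^dN^{1-1/q}}{\kappa(\log N)^2}.
\end{equation}

\emph{Step 2: the operator case.} Let $Z=\ell^2_N$, and define $\Lambda\colon\C^{\widetilde F}\to Z$ by $\Lambda v=\Theta^{-1}(\sum_tv(t)e(\xi_j\cdot t))_j$. It is admissible by \eqref{eq:RIP}. Let $G$ be $\C^N=Z^*$ with the norm $\|c\|_G=\|\iota c\|_{Z_\Lambda^*}$. By Lemma \ref{lem:twisted}, $\beta_G\lesssim1$. By \eqref{eq:iota},
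\begin{equation}\label{eq:G}
\|c\|_2\le\|c\|_G,\qquad\max_{t\in\widetilde F}\Big|\sum_jc_je(\xi_j\cdot t)\Big|\le2\kappa\Theta\|c\|_G .
\end{equation}

Let $\calB\subseteq G$ be the unit ball of $\ell^a_N$. We claim that $\beta(\calB)\lesssim1$. For $c\in\calB$ we have $\|c\|_2\le1$ and $\|\Lambda^*c\|_\infty\le N^{1/a'}/\Theta\le1$, by the choice of $N$. Let $\Sigma\colon\C^{\widetilde F}\to\C$ be the admissible map $\Sigma v=\sum_tv(t)$, and let $J$ be multiplication by $\Lambda^*c$. Then $c\Lambda=\Sigma J$. The functional $\iota c$ is the composition of $J\oplus c\colon Z_\Lambda\to\C_\Sigma$ with the contraction $\iota1\colon\C_\Sigma\to\C$. Lemma \ref{lem:twisted} and duality prove the claim.

Put $D_c=\operatorname{diag}(c)$. Hypothesis (a) of Proposition \ref{prop:factor} holds by \eqref{eq:matrix} and \eqref{eq:G}. Also $\|D_c\|$, $\|D_c\phi_x\|$ and $\|D_c^*\psi_y\|$ are at most $\|c\|_2\le\|c\|_G$, which gives the remaining hypotheses. We obtain $X_r$, $Y_r$, $f_x$, $g_y$ and an embedding $c\mapsto C_c$ of $\ell^a_N$ into $\calL(X_r,Y_r)$, with $\beta_{X_r},\beta_{Y_r},\calR(\ell^a_N)\lesssim1$.

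Let $m_r$ be equal to the $j$-th unit vector of $\ell^a_N$ on $R_j$, and zero elsewhere. By \eqref{eq:matrix}, $\langle\check m_r(y-x)f_x,g_y\rangle=N(\chi\sigma)(y-x)/(2\kappa\Theta)$. Now \eqref{eq:lower} follows from \eqref{eq:sum}.

\emph{Step 3: the scalar case.} Let $P_\varepsilon(t)=\sum_j\varepsilon_je(\xi_j\cdot t)$. Here $\Theta^2/N\ge r(\log N)^4$. By Hoeffding's inequality, for large $r$ the event $\max_{\widetilde F}|P_\varepsilon|>\Theta$ has probability at most $N^{-2}$. Consider
\[
\Xi_\varepsilon=\sum_{x,y\in F}(\chi\sigma)(y-x)|P_\varepsilon(y-x)|^2 .
\]
By \eqref{eq:sum}, $|\E\,\Xi_\varepsilon|\gtrsim N(Mr)^d$ and $|\Xi_\varepsilon|\lesssim N^2(Mr)^d$. So we can fix signs with $\max_{\widetilde F}|P_\varepsilon|\le\Theta$ and $|\Xi_\varepsilon|\gtrsim N(Mr)^d$.

Apply Proposition \ref{prop:factor} with $G=\C$, $\calB=\{1\}$ and the isometry $D_1=\operatorname{diag}(\varepsilon)$. Call the resulting target space $Y_r$, and rename $C_1f_x\in Y_r$ as $f_x$. In the notation of that proof, $f_x=(\delta_x,\Lambda_3\delta_x)$, so $\|f_x\|\le2\kappa$. For $m_r=\sum_j\varepsilon_j\one_{R_j}$ the sum in \eqref{eq:lower} equals $\Xi_\varepsilon/(2\kappa\Theta)$, which proves \eqref{eq:lower}.

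As a vector space, $Y_r=\C^F\times\C^F\times H$, with $f_x=(\delta_x,0,D_1\phi_x)$ and $g_y=(0,\delta_y,\psi_y)$. Let $H_r$ be the same vector space with its natural Hilbert norm. Then $\|f_x\|_{H_r}$ and $\|g_y\|_{H_r^*}$ are $\lesssim N^{1/2}$.

\emph{Step 4: conclusion.} In the operator case, let $X$ and $Y$ be the $\ell^2$-sums of the spaces $X_r$ and $Y_r$. Let $E\cong\ell^a$ be the $\ell^a$-sum of the spaces $\ell^a_N$, acting diagonally. By Fubini's theorem, $X$ and $Y$ are UMD and $\calR(E)<\infty$.

In the scalar case, let $E=\C I$ and
\[
X=Y=\Big[\big(\textstyle\bigoplus_rY_r\big)_{\ell^2},\big(\bigoplus_rH_r\big)_{\ell^2}\Big]_\theta,
\]
which is an intermediate UMD space. In both cases $\|f_x\|_X,\|g_y\|_{Y^*}\lesssim\kappa N^{\theta/2}$.

Fix $\varphi\in\mathcal S_c(\R^d;\C)$ with $\widehat\varphi=1$ on $[-1,1]^d$, and put $f=\sum_xf_x\varphi(\cdot-x)$ and $g=\sum_yg_y\varphi(\cdot-y)$. Then $\|f\|_p\|g\|_{p'}\lesssim\kappa^2N^\theta M^d$ for all $p$, and $\langle T_{m_r}f,g\rangle$ is the sum in \eqref{eq:lower}. Consider the bounded functionals
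\[
\Phi_r(m)=\frac{\langle T_mf,g\rangle}{\kappa^2N^\theta M^d},\qquad m\in V^s(\R^d;E).
\]
Testing on $m_r$ gives $\|\Phi_r\|\gtrsim N^{1/s'-1/q-6/\tau'-\theta}(\log N)^{-2}$, which tends to infinity by \eqref{eq:gap}. By the uniform boundedness principle there is an $m\in V^s(\R^d;E)$ with $\sup_r|\Phi_r(m)|=\infty$. For this $m$, the operator $T_m$ is unbounded for every $p\in(1,\infty)$.
\end{proof}

\section*{Open problems}

\begin{problem}
Determine the supremum of those $s$ for which every scalar $m\in V^s(\R)$ is a multiplier on $L^p(\R;X)$ for all UMD spaces $X$. By Theorem \ref{thm:scalar} it lies in $[\frac43,\frac32]$.
\end{problem}

The two lower bounds differ because in Step 3 we normalize $P_\varepsilon$ by its maximum, which is of order $\sqrt{Nr}$, while its typical size is $\sqrt N$. The $\ell^2$-valued polynomial $(e(\xi_j\cdot t))_j$ has constant norm and suffers no such loss. By Theorem \ref{thm:main}(ii), an improvement of $4/3$ would have to distinguish scalar symbols from Hilbert space valued ones.

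\begin{problem}
Does Theorem \ref{thm:main}(i) hold when $s'=(d+1)a'$?
\end{problem}

\begin{problem}
Is every scalar $m\in V^s(\R)$ with $s<2$ a multiplier on $L^p(\R;X)$ when $X$ is a UMD Banach function space?
\end{problem}

\end{document}
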